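\documentclass[oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tw}{tw}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\numberwithin{equation}{subsection}

\title{Polynomial growth and linear representations of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_n$ be the free group of rank $n\ge4$. We show that every finite-dimensional complex representation $\rho$ of a finite index subgroup of $\Aut(F_n)$ satisfies $\log\|\rho(\varphi)\|\le C(\log|\varphi|)^n$, where $|\varphi|$ is the total length of the images of the generators under~$\varphi$. We deduce that a subgroup of $\Out(F_n)$ has virtually unipotent image in every complex representation of $\Out(F_n)$ if and only if all its elements grow polynomially. In particular, every homomorphism $\Out(F_n)\to\Out(F_m)$ preserves polynomial growth, which answers a question of Hanany. To prove the estimate, we organise Stallings folds into a version of the Euclidean algorithm, and control its long steps using Hanany's solution of the Formanek--Zelmanov--Lubotzky conjecture.
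\end{abstract}
\maketitle

\section{Introduction}

A basic rigidity property of the group $\SL_n(\ZZ)$ for $n\ge3$ is that its unipotent elements are mapped, by any linear representation, to matrices whose eigenvalues are roots of unity. One explanation is geometric: the $k^\text{th}$ power of a unipotent matrix is a product of $O(\log k)$ generators, and in general the word length of a matrix is comparable with the logarithm of its norm~\cite{LMR}. For mapping class groups of genus at least three, Dehn twists display similar rigidity~\cite{Bridson}. In the group $\Out(F_n)$ of outer automorphisms of a free group, the role of unipotent matrices is played, up to taking powers, by the polynomially growing elements~\cite{BFH}. However, the explanation above is not available for them, since infinite cyclic subgroups of $\Out(F_n)$ are undistorted~\cite{Alibegovic}.

Formanek and Procesi~\cite{FP} proved that for $n\ge3$ every representation of $\Aut(F_n)$ has virtually solvable image on the inner automorphisms coming from a proper free factor; a new proof and refinements were given by Avni and Gelander~\cite{AG}. Recently Hanany~\cite{Hanany} established the Formanek--Zelmanov--Lubotzky conjecture in characteristic zero: the image of the whole group $\Inn(F_n)$ is virtually unipotent. He called an element of $\Out(F_n)$ \emph{persistently polynomially growing} if its image under every homomorphism $\Out(F_n)\to\Out(F_m)$, $m\ge2$, grows polynomially, and obtained examples of such elements from inner automorphisms of free groups of smaller rank. He then asked whether for $n\ge4$ every polynomially growing element has this property \cite[Question~1.7]{Hanany}. The goal of this paper is to show that the answer is positive, and that it follows from an estimate valid for all automorphisms.

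Denote by $|\varphi|$ the total length of the images of the generators under an automorphism~$\varphi$. Our main result, Theorem~\ref{thm:norm}, says that for $n\ge4$ every representation $\rho$ of a finite index subgroup of $\Aut(F_n)$, over a field of characteristic zero with an absolute value, satisfies
\[
\log\|\rho(\varphi)\|\le C\,(\log|\varphi|)^n.
\]
For comparison, the word metric only gives $\log\|\rho(\varphi)\|\le C|\varphi|$. Applying the estimate to powers of an element, we find that polynomial growth can be read off from the representation theory: a subgroup of $\Out(F_n)$ consists of polynomially growing elements exactly when its image is virtually unipotent in every complex representation of $\Out(F_n)$ (Theorem~\ref{thm:characterisation}). The answer to Hanany's question follows, and it holds for homomorphisms defined on finite index subgroups as well (Corollary~\ref{cor:persistent}). The condition $n\ge4$ cannot be relaxed.

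The proof has a combinatorial part and a representation-theoretic part. In the former, we show that an automorphism can be assembled from polylogarithmically many moves, provided that one move may multiply a generator by an arbitrarily long word in the other generators, or conjugate by an arbitrarily long word. Performing many reductions at once in this manner is a familiar idea from algorithms on compressed data, see~\cite{AHT,Linton}; the version that we need is proved here directly from the properties of Stallings folds~\cite{Stallings}. In the latter part, we show that a long move has polynomially bounded norm in every representation. That step relies on the main theorem of the preprint~\cite{Hanany}, and our applications use one more theorem from it; both are stated in Section~\ref{sec:hanany}.

The paper is organised as follows. Section~\ref{sec:background} collects the background on growth, folds and linear groups. In Section~\ref{sec:euclid}, we introduce the twist length of an automorphism and bound it from above. The norm estimate is proved in Section~\ref{sec:norm}. In Section~\ref{sec:growth}, we apply it to polynomially growing subgroups and to homomorphisms between outer automorphism groups.

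\section{Automorphisms, graphs, representations}\label{sec:background}

Throughout the paper, $F_n$ is the free group on $x_1,\ldots,x_n$, where $n\ge2$. Automorphisms are composed from right to left, and $\iota_w$ is the inner automorphism $x\mapsto wxw^{-1}$. All graphs are finite and all representations are finite-dimensional.

\subsection{Growth}
For $w\in F_n$ we denote by $|w|$ its reduced length, and by $\ell(w)$ its cyclically reduced length. For $\varphi\in\Aut(F_n)$ we put
\begin{equation}
|\varphi|=|\varphi(x_1)|+\cdots+|\varphi(x_n)|\ge2.
\end{equation}
The outer class of $\varphi$ is \emph{polynomially growing} if for each $w$ the sequence $\ell(\varphi^k(w))$, $k\ge1$, is bounded by a polynomial in~$k$. Otherwise one of these sequences grows exponentially~\cite{BH,Levitt}, and the class is \emph{exponentially growing}. We call an automorphism polynomially growing if its outer class is, and a subgroup of $\Aut(F_n)$ or $\Out(F_n)$ polynomially growing if all its elements are. The following observation is standard.

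\begin{proposition}\label{prop:representatives}
If $\varphi$ is polynomially growing, then there are automorphisms $\psi_k\in\Inn(F_n)\varphi^k$ for which $|\psi_k|$ is bounded by a polynomial in~$k$.
\end{proposition}

\begin{proof}
Put $u_i=\varphi^k(x_i)$, and let $R$ be the largest of the numbers $\ell(u_i)$ and $\ell(u_iu_j)$; it is bounded by a polynomial in~$k$. Let $A_i$ be the axis of $u_i$ in the Cayley tree. If $A_i$ and $A_j$ are disjoint, then $\ell(u_iu_j)=\ell(u_i)+\ell(u_j)+2d(A_i,A_j)$. Hence the $R$-neighbourhoods of the axes are pairwise intersecting subtrees, and so they have a common vertex~$g$. We have $|g^{-1}u_ig|=\ell(u_i)+2d(g,A_i)\le3R$ for all $i$, and we may take $\psi_k=\iota_g^{-1}\varphi^k$.
\end{proof}

\subsection{Labelled graphs and folds}\label{sec:folds}
A \emph{labelled graph} is a graph whose edges are oriented and labelled by the generators~$x_i$. Each path spells a word, so a connected labelled graph $\Theta$ with a vertex $v$ comes with a homomorphism $\pi_1(\Theta,v)\to F_n$. The \emph{rank} of $\Theta$ is that of its fundamental group. If the rank is positive, the \emph{core} of $\Theta$ is the smallest connected subgraph carrying the fundamental group; it has no vertices of valence one. For the core of a tree we take any one of its vertices.

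A \emph{fold} identifies two distinct edges that have the same label and either both start or both end at some vertex, which we call the \emph{centre} of the fold. A graph that admits no folds is \emph{folded}. We use the following facts from~\cite{Stallings}.
\begin{enumerate}
\item Every maximal sequence of folds of $\Theta$ leads to the same folded quotient~$\overline{\Theta}$.
\item If $\Theta$ is connected and $\pi_1(\Theta,v)\to F_n$ is injective, then in every fold of such a sequence the ends of the two edges opposite to the centre are distinct vertices, and the fold is a homotopy equivalence.
\item A label-preserving map between connected folded graphs which is an isomorphism on fundamental groups is an embedding.
\end{enumerate}

\subsection{Linear groups}
A matrix is \emph{quasi-unipotent} if its eigenvalues are roots of unity. A group of matrices is \emph{unipotent} if all its elements are unipotent, and \emph{virtually unipotent} if it has a unipotent subgroup of finite index. By Kolchin's theorem, a unipotent group is conjugate to a group of upper unitriangular matrices. If the field $K$ is equipped with an absolute value, archimedean or not, we use the submultiplicative norm $\|(a_{ij})\|=\max_i\sum_j|a_{ij}|$.

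\begin{proposition}\label{prop:unipotent-norm}
If $\sigma\colon F_r\to\GL_d(K)$ has virtually unipotent image, then there is a constant $C$ such that $\log\|\sigma(w)\|\le C\log(2+|w|)$ for all $w\in F_r$.
\end{proposition}

\begin{proof}
A change of basis alters norms by a bounded factor, so we may assume that a finite index subgroup $N$ is mapped to upper unitriangular matrices. By Schreier rewriting, $w$ is a product of at most $|w|$ elements from a fixed finite subset of $N$ and one of finitely many coset representatives. When we expand a product $(1+B_1)\cdots(1+B_m)$ with all $B_i$ strictly upper triangular, only the terms with fewer than $d$ factors $B_i$ survive. There are at most $(m+1)^d$ of them, and in our situation their norms are uniformly bounded.
\end{proof}

We shall also need a lemma of Tits \cite[Lemma~4.1]{Tits}: if $K$ is a finitely generated field and $\lambda\in K^\times$ is not a root of unity, then $|\lambda|\ne1$ for some absolute value on~$K$.

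\subsection{Two theorems of Hanany}\label{sec:hanany}

\begin{theorem}[{\cite[Theorem~1.2]{Hanany}}]\label{thm:FZL}
Let $r\ge3$. For every representation $\Aut(F_r)\to\GL_d(\CC)$, the image of $\Inn(F_r)$ is virtually unipotent.
\end{theorem}

The second theorem builds on the work of Liu~\cite{Liu} and Hadari~\cite{Hadari}.

\begin{theorem}[{\cite[Theorem~1.4]{Hanany}}]\label{thm:homological}
Let $\Phi\in\Out(F_m)$ be exponentially growing. Then there is a finite index subgroup $M\le F_m$, preserved by a representative $\varphi$ of $\Phi$, such that $\varphi$ has an eigenvalue off the unit circle on $H_1(M;\CC)$.
\end{theorem}

\section{A Euclidean algorithm for automorphisms}\label{sec:euclid}

In this section $n\ge2$ is arbitrary, and the constants implicit in the notation $O(\cdot)$ depend only on~$n$.

\subsection{The twist length}
If $w$ is a word in the generators other than $x_i$, the \emph{twist} $\tau_{i,w}$ is the automorphism that sends $x_i$ to $x_iw$ and fixes the remaining generators.

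\begin{definition}
The \emph{elementary automorphisms} are the signed permutations of the generators, the twists $\tau_{i,w}$, and the inner automorphisms~$\iota_w$. We give weight $1$ to a signed permutation, and weight $\log(2+|w|)$ to $\tau_{i,w}$ and to~$\iota_w$. The \emph{twist length} $\tw(\varphi)$ is the least total weight of a factorisation of $\varphi$ into elementary automorphisms.
\end{definition}

By Nielsen's theorem the twist length is finite, and clearly
\begin{equation}
\tw(\varphi^{-1})=\tw(\varphi),\qquad \tw(\varphi\psi)\le\tw(\varphi)+\tw(\psi).
\end{equation}
Note that the left multiplication $x_i\mapsto wx_i$ is the conjugate of $\tau_{i,w^{-1}}$ by the inversion of $x_i$, so its twist length is at most $2+\log(2+|w|)$.

\subsection{Marked graphs}

\begin{definition}
A \emph{marked graph} is a connected labelled graph $\Delta$ with a base vertex $b$ for which $\pi_1(\Delta,b)\to F_n$ is an isomorphism. A spanning tree of $\Delta$, together with a numbering and a choice of direction of the $n$ remaining edges, determines a basis $u_1,\ldots,u_n$ of $F_n$. We say that the automorphism $x_i\mapsto u_i$ is \emph{associated} to~$\Delta$. For two marked graphs we put
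\begin{equation}
D(\Delta,\Delta')=\max\tw(\varphi^{-1}\varphi'),
\end{equation}
where the maximum is over all $\varphi$ associated to $\Delta$ and all $\varphi'$ associated to~$\Delta'$.
\end{definition}

The function $D$ is symmetric and satisfies the triangle inequality.

\begin{proposition}\label{prop:tree-change}
For every marked graph we have $D(\Delta,\Delta)=O(1)$.
\end{proposition}

\begin{proof}
A basis loop defined by one spanning tree crosses each edge at most twice, so it has length at most $2n$ as a word in the basis defined by another spanning tree. Thus $|\varphi^{-1}\varphi'|\le2n^2$, and only finitely many automorphisms satisfy this inequality.
\end{proof}

Consequently, to estimate $D(\Delta,\Delta')$ up to a bounded error, it suffices to consider one convenient pair of spanning trees.

Let $\Theta$ be a connected subgraph of a marked graph~$\Delta$. By \emph{folding $\Theta$} we mean passing to the pushout
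\begin{equation}
\Delta_\Theta=\Delta\cup_\Theta\overline{\Theta};
\end{equation}
no edge outside $\Theta$ is identified with any other edge. The fundamental group of $\Theta$ injects into $F_n$, so the map $\Delta\to\Delta_\Theta$ is a homotopy equivalence. Hence $\Delta_\Theta$ is a marked graph, and it has no more edges than~$\Delta$.

Suppose that we fold a connected subgraph of~$\Theta$. Then $\Theta$ is mapped onto its image by a homotopy equivalence, so the core of the image of $\Theta$ lies in the image of the core of~$\Theta$. Moreover, by the uniqueness of the folded quotient, folding the image of $\Theta$ afterwards produces~$\Delta_\Theta$. We shall use these two observations without further mention.

\subsection{Subgraphs with a folded core}
When the core of $\Theta$ is already folded, the only thing that may happen is that the trees attached to the core wrap around it. This may take many folds, but it amounts to a bounded number of twists; it is the analogue of one division with remainder.

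\begin{proposition}\label{prop:division}
Let $\Delta$ be a marked graph with at most $L$ edges, and let $\Theta$ be a connected subgraph whose core is folded. Then $D(\Delta,\Delta_\Theta)=O(\log L)$. If $\Theta$ is a tree, then $D(\Delta,\Delta_\Theta)=O(1)$.
\end{proposition}

\begin{proof}
Let $\Theta_0$ be the core of $\Theta$, let $k$ be its rank, and fix a vertex $v$ of~$\Theta_0$. The map $\Theta_0\to\overline{\Theta}$ is a homotopy equivalence between folded graphs, and hence an embedding. Therefore both $\Theta$ and $\overline{\Theta}$ are obtained from $\Theta_0$ by attaching trees.

Choose a spanning tree of $\Theta_0$, and add the attached trees to obtain spanning trees of $\Theta$ and of~$\overline{\Theta}$. Collapsing $\Theta$ in $\Delta$ and collapsing $\overline{\Theta}$ in $\Delta_\Theta$ give the same graph. Adding the edges of a spanning tree of that graph, we obtain spanning trees of $\Delta$ and of~$\Delta_\Theta$. We write $[p,q]$ for the geodesic from $p$ to $q$ in either of these trees, and $\bar p$ for the image in $\overline{\Theta}$ of a vertex $p$ of~$\Theta$.

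The two trees omit the same edges, $k$ of them in $\Theta_0$ and $n-k$ outside~$\Theta$. They define bases
\begin{equation}
a_1,\ldots,a_k,y_{k+1},\ldots,y_n\quad\text{and}\quad a_1,\ldots,a_k,y'_{k+1},\ldots,y'_n
\end{equation}
of $\pi_1(\Delta,v)$ and $\pi_1(\Delta_\Theta,v)$, where the loops $a_i$ lie in~$\Theta_0$. For a vertex $p$ of $\Theta$, let $\alpha_p\in\pi_1(\overline{\Theta},v)$ be the class of the image of $[v,p]$ followed by $[\bar p,v]$. The first of these two paths has at most $L$ edges and the second lies in the spanning tree, so $\alpha_p$ is a word of length at most $L$ in $a_1,\ldots,a_k$.

A geodesic of the spanning tree that leaves $\Theta$ never returns to it. Hence $y_j=[v,p_j]\gamma_j[q_j,v]$, where $p_j$ and $q_j$ are vertices of $\Theta$ and the path $\gamma_j$ uses no edges of~$\Theta$, and we have $y_j'=[v,\bar p_j]\gamma_j[\bar q_j,v]$. Thus the map $\Delta\to\Delta_\Theta$ acts by
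\begin{equation}
a_i\mapsto a_i,\qquad y_j\mapsto\alpha_{p_j}\,y'_j\,\alpha_{q_j}^{-1}.
\end{equation}
Similarly, the geodesic from the base vertex $b$ to $v$ has the form $\delta[r,v]$, where $r$ is a vertex of $\Theta$ and $\delta$ uses no edges of~$\Theta$. Its image is homotopic to the corresponding geodesic $\delta[\bar r,v]$ of $\Delta_\Theta$ followed by~$\alpha_r^{-1}$.

Let $\varphi$ and $\varphi'$ be the automorphisms associated to $\Delta$ and $\Delta_\Theta$ by our choices, and regard each $\alpha_p$ as a word in $x_1,\ldots,x_k$. We have shown that
\begin{equation}
\varphi=\varphi'\,\iota_{\alpha_r}^{-1}\,\theta,
\end{equation}
where $\theta$ fixes $x_1,\ldots,x_k$ and sends $x_j$ to $\alpha_{p_j}x_j\alpha_{q_j}^{-1}$ for $j>k$. The automorphism $\theta$ is a product of at most $2n$ left and right multiplications by words of length at most $L$, so $\tw(\iota_{\alpha_r}^{-1}\theta)=O(\log L)$. If $k=0$, then all the $\alpha_p$ are trivial and $\varphi=\varphi'$. It remains to apply Proposition~\ref{prop:tree-change}.
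\end{proof}

\subsection{Shrinking the core}
We now show that by folding subgraphs of smaller rank one can either make the core folded or remove a definite proportion of its edges.

\begin{proposition}\label{prop:shrinking}
Let $\Theta$ be a connected subgraph of a marked graph. Suppose that $\Theta$ has rank $k\ge1$ and that its core has $s\ge36n$ edges. Then one can successively fold at most three connected subgraphs of rank less than $k$, each contained in the current image of $\Theta$, so that the core of the final image of $\Theta$ either is folded or has at most $\bigl(1-\frac1{24n}\bigr)s$ edges.
\end{proposition}

\begin{proof}
Let $\Theta_0$ be the core. It is either a cycle or a union of at most $3k-3$ arcs whose interior vertices have valence two. Deleting the first and the last edge of the cycle or of the longest arc, we obtain an embedded path $P$ of length
\begin{equation}
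t\ge\frac{s}{3n}-2,
\end{equation}
all of whose vertices have valence two in~$\Theta_0$. Since $s\ge36n$, we have
\begin{equation}\label{eq:gain}
\frac t4-1\ge\frac{s}{12n}-\frac32\ge\frac{s}{24n}>1.
\end{equation}

We first fold $P$, which has rank zero. Let $Q$ be the geodesic in the tree $\overline{P}$ between the images of the endpoints of~$P$. It spells a reduced word, of length $t'\le t$ say. The image of $\Theta_0$ deformation retracts onto the subgraph $\Theta_1$ in which $P$ is replaced by $Q$, and this subgraph has $s-t+t'$ edges. If $t'\le t/2$, we are done by~\eqref{eq:gain}.

Suppose that $t'>t/2$. Then $\Theta_1$ is homeomorphic to $\Theta_0$, so it is the core of the image of~$\Theta$. Choose an edge $e$ of $Q$ that has at least
\begin{equation}
m=\left\lfloor\frac{t'-1}{2}\right\rfloor\ge\frac t4-1
\end{equation}
edges of $Q$ on each side. Let $\Theta_2$ be obtained from $\Theta_1$ by removing the interior of~$e$. If $\Theta_2$ is connected, it has rank $k-1$. Otherwise it has two components, whose ranks add up to $k$ and are both positive because $\Theta_1$ has no vertices of valence one. In either case each component has rank less than $k$, and we fold these components. If this takes at least $m$ folds, then the image of $\Theta_1$ has at most $s-m$ edges, and we are again done by~\eqref{eq:gain}.

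Suppose finally that it takes fewer than $m$ folds. We claim that the image of $\Theta_1$ is then folded. Call a path a \emph{tail} if it spells a reduced word, its interior vertices have valence two, and its last vertex has valence one. In $\Theta_2$, each endpoint of $e$ is the last vertex of a tail of length~$m$. The centre of a fold cannot be an interior vertex or the last vertex of a tail, so no edge of a tail except the first can take part in a fold. Hence, if a tail has length $l\ge2$, its last $l-1$ edges still form a tail after one fold. It follows that when the components of $\Theta_2$ have been folded, each endpoint of $e$ still has valence one and is incident to the same edge of $Q$ as before. Since $Q$ spells a reduced word, putting $e$ back does not create any possible folds. This proves the claim, and the core of the image of $\Theta$, being a subgraph of the image of $\Theta_1$, is folded too.
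\end{proof}

\subsection{The bound on the twist length}

\begin{theorem}\label{thm:euclid}
For each $n\ge2$ there is a constant $C_n$ such that
\begin{equation}
\tw(\varphi)\le C_n(\log|\varphi|)^n\quad\text{for all }\varphi\in\Aut(F_n).
\end{equation}
\end{theorem}

\begin{proof}
We prove by induction on $k\le n$ that if $\Delta$ is a marked graph with at most $L$ edges and $\Theta$ is a connected subgraph of rank at most $k$, then
\begin{equation}\label{eq:induction}
D(\Delta,\Delta_\Theta)=O\bigl((\log L)^k\bigr).
\end{equation}
Note that $L\ge2$, and that every graph obtained from $\Delta$ by folds has at most $L$ edges. The case $k=0$ is contained in Proposition~\ref{prop:division}.

Let $\Theta$ have rank $k\ge1$. We apply Proposition~\ref{prop:shrinking} repeatedly, until the core of the image of $\Theta$ is folded or has fewer than $36n$ edges. This takes $O(\log L)$ rounds. In each round at most three subgraphs of rank less than $k$ are folded, so by the induction hypothesis all the rounds together contribute $O((\log L)^k)$ to~$D$.

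If the core is not yet folded, we fold it one fold at a time, which requires fewer than $36n$ folds. By the second fact of Section~\ref{sec:folds}, the two edges identified by such a fold form either a tree or a loop with one edge attached. This subgraph has a folded core, so by Proposition~\ref{prop:division} each of these folds contributes $O(\log L)$.

The image of $\Theta$ now has a folded core. Folding it gives $\Delta_\Theta$ and, by Proposition~\ref{prop:division}, contributes a further $O(\log L)$. The triangle inequality yields~\eqref{eq:induction}.

Given $\varphi$, let $\Delta$ be the wedge of $n$ loops spelling $\varphi(x_1),\ldots,\varphi(x_n)$. It is a marked graph with $|\varphi|$ edges, and $\varphi$ is associated to it. By the third fact of Section~\ref{sec:folds}, the graph $\overline{\Delta}$ embeds in the rose with $n$ edges labelled $x_1,\ldots,x_n$, and hence coincides with it. The identity is associated to the rose, so the theorem follows from~\eqref{eq:induction} with $\Theta=\Delta$.
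\end{proof}

\section{Norms in linear representations}\label{sec:norm}

\subsection{The twist groups}
Write $F_{n-1}=\langle x_1,\ldots,x_{n-1}\rangle$, and let $\Aut(F_{n-1})$ act on $F_n$ fixing~$x_n$. The map $w\mapsto\tau_{n,w}$ is a homomorphism $F_{n-1}\to\Aut(F_n)$, and
\begin{equation}\label{eq:equivariance}
\alpha\,\tau_{n,w}\,\alpha^{-1}=\tau_{n,\alpha(w)}\quad\text{for }\alpha\in\Aut(F_{n-1}).
\end{equation}
Twists are not inner, but this formula allows one to apply Theorem~\ref{thm:FZL} to them. We do so by acting on the algebra spanned by their images, a device also used in~\cite{AG} for characteristic representations.

\begin{proposition}\label{prop:twists}
Let $n\ge4$, let $K$ be a field of characteristic zero, and let $\rho\colon\Aut(F_n)\to\GL_d(K)$ be a representation. Then the image of $\Inn(F_n)$ is virtually unipotent, and so is the image of the group $\{\tau_{i,w}\}_w$ for each~$i$.
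\end{proposition}

\begin{proof}
The matrix entries generate a finitely generated field, which embeds in $\CC$, so we may assume that $K=\CC$. The first claim is Theorem~\ref{thm:FZL}. The twist groups are conjugate to one another, so for the second claim it is enough to consider $\sigma(w)=\rho(\tau_{n,w})$. Let $G$ be the Zariski closure of $\sigma(F_{n-1})$, and let $A$ be its linear span in the algebra of matrices.

By~\eqref{eq:equivariance}, conjugation by $\rho(\alpha)$ defines a representation of $\Aut(F_{n-1})$ on $A$ in which $\alpha$ sends $\sigma(w)$ to $\sigma(\alpha(w))$. In particular, the inner automorphism of $F_{n-1}$ given by $u$ acts as conjugation by~$\sigma(u)$. Since $n-1\ge3$, Theorem~\ref{thm:FZL} shows that the conjugation action of $\sigma(F_{n-1})$ on $A$ has virtually unipotent image, and hence so does that of~$G$. A maximal torus $T$ of $G$ therefore acts trivially on $A$, which means that it is central in~$G$. Maximal tori are conjugate, so $T$ is the only one, and it is normalised by $\rho(\Aut(F_{n-1}))$.

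Let $\CC^d=\bigoplus_\chi V_\chi$ be the decomposition into nonzero weight spaces of~$T$. These spaces are preserved by $G$ and permuted by $\Aut(F_{n-1})$. By~\eqref{eq:equivariance}, the homomorphism
\begin{equation}
\delta_\chi\colon F_{n-1}\to\CC^\times,\qquad \delta_\chi(w)=\det\bigl(\sigma(w)|_{V_\chi}\bigr),
\end{equation}
is invariant under the stabiliser of~$V_\chi$. That stabiliser has finite index, so for some $N\ge1$ it contains all the automorphisms $x_i\mapsto x_ix_j^N$ with $i\ne j$. Hence $\delta_\chi(x_j)^N=1$ for all $j\le n-1$. It follows that $\det(g|_{V_\chi})^N=1$ for all $g\in G$. Restricting to $T$, we obtain $\chi^{N\dim V_\chi}=1$, so $\chi$ is trivial. Thus $T$ is trivial, and a connected linear algebraic group with a trivial maximal torus is unipotent. Therefore $G$ is virtually unipotent.
\end{proof}

\subsection{The estimate}

\begin{theorem}\label{thm:norm}
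Let $n\ge4$, let $\Gamma$ be a finite index subgroup of $\Aut(F_n)$, and let $K$ be a field of characteristic zero with an absolute value. For every representation $\rho\colon\Gamma\to\GL_d(K)$ there is a constant $C$ such that
\begin{equation}\label{eq:main}
\log\|\rho(\varphi)^{\pm1}\|\le C(\log|\varphi|)^n\quad\text{for all }\varphi\in\Gamma.
\end{equation}
\end{theorem}

\begin{proof}
For $\varphi\in\Gamma$, the matrix $\rho(\varphi)$ is a diagonal block of the matrix of $\varphi$ in the induced representation. So we may assume that $\Gamma=\Aut(F_n)$. By Propositions~\ref{prop:twists} and~\ref{prop:unipotent-norm}, and since there are finitely many signed permutations, there is a constant $C'$ such that for every elementary automorphism $\psi$ the number $\log\|\rho(\psi)\|$ is at most $C'$ times the weight of~$\psi$. The norm is submultiplicative, so
\begin{equation}
\log\|\rho(\varphi)^{\pm1}\|\le C'\tw(\varphi^{\pm1})=C'\tw(\varphi),
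\end{equation}
and Theorem~\ref{thm:euclid} completes the proof.
\end{proof}

\begin{remark}
The representation of $\Aut(F_n)$ on $H_1(F_n;\CC)$ shows that the exponent in~\eqref{eq:main} cannot be less than~$1$. We do not claim that the exponent $n$ is optimal, and we do not know whether it can always be replaced by~$1$.
\end{remark}

\section{Persistence of polynomial growth}\label{sec:growth}

\subsection{Polynomially growing subgroups}

\begin{theorem}\label{thm:unipotent}
Let $n\ge4$, let $\Gamma$ be a finite index subgroup of $\Aut(F_n)$ or of $\Out(F_n)$, and let $\rho\colon\Gamma\to\GL_d(K)$ be a representation over a field of characteristic zero. Then $\rho$ maps every polynomially growing element of $\Gamma$ to a quasi-unipotent matrix. Furthermore, there is a finite index subgroup $\Gamma_\rho\le\Gamma$ such that $\rho(H\cap\Gamma_\rho)$ is unipotent for every polynomially growing subgroup $H\le\Gamma$.
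\end{theorem}

\begin{proof}
To prove the first statement, we may pull $\rho$ back and induce it, and so assume that $\Gamma=\Aut(F_n)$. Let $\varphi$ be polynomially growing. We may also assume that $K$ is finitely generated and contains the eigenvalues of~$\rho(\varphi)$. Replacing $\rho$ by the direct sum of its composition factors does not change these eigenvalues, so let $\rho$ be semisimple.

By Proposition~\ref{prop:twists}, some characteristic finite index subgroup of $\Inn(F_n)$ has unipotent image. Its fixed vectors in a simple summand form a nonzero subspace, which is invariant because the subgroup is normal in $\Aut(F_n)$. Hence this subgroup acts trivially, and $\rho(\Inn(F_n))$ is finite. Fix any absolute value on $K$, and let $\psi_k$ be as in Proposition~\ref{prop:representatives}. The matrices $\rho(\varphi)^k$ and $\rho(\psi_k)$ differ by an element of a fixed finite group, so Theorem~\ref{thm:norm} gives a constant $C$ with
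\begin{equation}
\log\|\rho(\varphi)^{\pm k}\|\le C(\log k)^n\quad\text{for all }k\ge2.
\end{equation}
If $\lambda$ is an eigenvalue of $\rho(\varphi)$, then $|\lambda|^{\pm k}\le\|\rho(\varphi)^{\pm k}\|$, and so $|\lambda|=1$. Since the absolute value was arbitrary, $\lambda$ is a root of unity by the lemma of Tits.

For the second statement we return to the original $\Gamma$ and~$\rho$. The group $\Gamma$ is finitely generated, so the entries of $\rho(\Gamma)$ generate a finitely generated ring. Only finitely many roots of unity $\zeta\ne1$ have degree at most $d$ over its field of fractions. Adjoin all these $\zeta$, together with the elements $(1-\zeta)^{-1}$, and call the resulting ring~$R$. Let $\mathfrak{m}$ be a maximal ideal of $R$; the field $R/\mathfrak{m}$ is finite. Define $\Gamma_\rho$ to be the kernel of $\Gamma\to\GL_d(R/\mathfrak{m})$. The characteristic polynomial of a matrix in $\rho(\Gamma_\rho)$ is congruent to $(z-1)^d$ modulo $\mathfrak{m}$, so it does not vanish at any of the~$\zeta$. Thus every quasi-unipotent matrix in $\rho(\Gamma_\rho)$ is unipotent, and the second statement follows from the first.
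\end{proof}

\begin{remark}
A unipotent unitary matrix is trivial. So for $n\ge4$ the polynomially growing subgroups have finite images, of uniformly bounded order, in any given finite-dimensional unitary representation of~$\Out(F_n)$.
\end{remark}

\subsection{Detecting exponential growth}
The converse is a reformulation of Theorem~\ref{thm:homological}; the only point to check is that one obtains a representation of the outer automorphism group.

\begin{proposition}\label{prop:detect}
Let $m\ge2$, and let $\Phi\in\Out(F_m)$ be exponentially growing. Then there is a representation of $\Out(F_m)$ over $\QQ$ in which $\Phi$ is not quasi-unipotent.
\end{proposition}

\begin{proof}
Take $M$ and $\varphi$ as in Theorem~\ref{thm:homological}, and let $N\le M$ be a characteristic finite index subgroup of~$F_m$. The group $\Aut(F_m)$ acts on $H_1(N;\ZZ)$; denote this representation by~$\eta$. The map $H_1(N;\CC)\to H_1(M;\CC)$ is surjective and commutes with $\varphi$, so $\eta(\varphi)$ has an eigenvalue off the unit circle.

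Let $\Lambda$ be the kernel of the reduction of $\eta$ modulo~$3$. By Minkowski's lemma, $\eta(\Lambda)$ is torsion-free. On the other hand, $\eta(\Inn(F_m))$ is a quotient of $F_m/N$ and so is finite. Hence $\eta$ is trivial on $\Lambda\cap\Inn(F_m)$, and defines a representation of the image of $\Lambda$ in $\Out(F_m)$, which has finite index. We induce it to $\Out(F_m)$. If $\varphi^k\in\Lambda$ with $k\ge1$, then the eigenvalues of $\Phi^k$ in the induced representation include those of $\eta(\varphi)^k$, so $\Phi$ is not quasi-unipotent.
\end{proof}

\begin{theorem}\label{thm:characterisation}
Let $n\ge4$. For a subgroup $H$ of $\Out(F_n)$, the following conditions are equivalent:
\begin{enumerate}
\item $H$ is polynomially growing;
\item the image of $H$ is virtually unipotent in every complex representation of $\Out(F_n)$;
\item each element of $H$ is quasi-unipotent in every representation of $\Out(F_n)$ over~$\QQ$.
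\end{enumerate}
The same holds with $\Aut(F_n)$ in place of $\Out(F_n)$.
\end{theorem}

\begin{proof}
The first condition implies the second by Theorem~\ref{thm:unipotent}, and the second clearly implies the third. The third implies the first by Proposition~\ref{prop:detect}; in the case of $\Aut(F_n)$, we pull back the representation constructed there.
\end{proof}

\subsection{Homomorphisms between outer automorphism groups}
We can now answer \cite[Question~1.7]{Hanany}.

\begin{corollary}\label{cor:persistent}
Let $n\ge4$ and $m\ge2$, and let $\Gamma$ be a finite index subgroup of $\Aut(F_n)$ or of $\Out(F_n)$. Every homomorphism $f\colon\Gamma\to\Out(F_m)$ maps polynomially growing elements to polynomially growing elements. In particular, an element of $\Out(F_n)$ is persistently polynomially growing if and only if it is polynomially growing.
\end{corollary}

\begin{proof}
Suppose that $\Phi\in\Gamma$ is polynomially growing and that $f(\Phi)$ is not. By Proposition~\ref{prop:detect}, there is a representation $\eta$ of $\Out(F_m)$ over $\QQ$ in which $f(\Phi)$ is not quasi-unipotent. This contradicts Theorem~\ref{thm:unipotent} applied to $\eta\circ f$. The remaining implication in the last statement follows by taking $f$ to be the identity.
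\end{proof}

\begin{remark}
For $n=2$ and $n=3$ there are polynomially growing elements of $\Out(F_n)$ that are not persistently polynomially growing, see \cite[Remark~1.8]{Hanany}; for $n=3$ the examples come from the largeness of $\Out(F_3)$ proved in~\cite{GL}. For the group $\Out(F_n)$, our derivation of Theorem~\ref{thm:unipotent} and Corollary~\ref{cor:persistent} uses the condition on $n$ only through the estimate~\eqref{eq:main}. Therefore Theorems~\ref{thm:norm}, \ref{thm:unipotent} and~\ref{thm:characterisation} all fail in these two ranks, even though Theorem~\ref{thm:euclid} remains valid there.
\end{remark}

\end{document}
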